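# Universally Optimal Information Spreading Using Tree Packings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how fast $k$ messages can be spread to all $n$ nodes of an unknown network whose links carry $O(\log n)$ bits per round (the CONGEST model). Let $\tau$ be the optimal time for the given instance over all protocols, including those that know the graph and use randomness and arbitrary network coding. We give a single deterministic protocol that finishes in $O(\tau\log^4 n)$ rounds on every graph and for every placement of the messages. This solves the problem of universally optimal broadcast, raised by Ghaffari in 2015. Solutions were previously known for expanders and for $k=\Omega(n)$.

The main step is a distributed tree packing. If every two nodes are joined by $\lambda$ edge-disjoint paths of length at most $h$, we construct $\lambda$ spanning trees of depth $O(h\log n)$ and congestion $O(\log n)$ in $O(h\log^4 n)$ rounds, regardless of $\lambda$. We also show that when each message has its own set of sinks, network coding reduces the completion time by a factor of at most $O(\log^2 n)$.

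## 1 Introduction

In the *$k$-dissemination* problem, $k$ messages are placed at nodes of a network and every node must learn all of them. Packets have bounded size, and the nodes do not know the topology. We would like one protocol whose stopping time is close to the best possible on whichever graph it runs.

Avin, Borokhovich, Censor-Hillel and Lotker [2] pursued this goal for gossip, where a node initiates one exchange per round. Their protocol TAG builds a spanning tree and pipelines the messages over it. Gossip needs $\Omega(k)$ rounds on every graph, so one tree is enough, and TAG is order optimal whenever the tree is shallow and can be built quickly.

When a node may use all its links in each round, as in CONGEST, the optimum depends much more on the graph. One tree gives $O(k+D)$ rounds, where $D$ is the diameter, but a well-connected graph can be polynomially faster. The protocol must then discover many short, nearly disjoint routes, in no more time than it takes to use them.

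Random linear network coding avoids the search for routes and is optimal in great generality [15]. However, every coded packet carries $k$ coefficients. This is harmless for the very long messages assumed in [2]. With packets of $O(\log n)$ bits, sending one such header already takes $\Omega(k/\log n)$ rounds.

Ghaffari [12] asked for a *universally optimal* protocol with small packets: one that is within polylogarithmic factors of the optimum on every graph. We give such a protocol.

### 1.1 Overview of Our Results

Our benchmark $\tau$ is the stopping time of the best protocol designed for the given graph and placement of messages. That protocol may use shared randomness and any coding. Our main result (Theorem 4) is that a deterministic protocol, *Tree Packing Spreading* (TPS), finishes in $O(\tau\log^4 n)$ rounds on **every graph**. TPS has no prior knowledge of the graph or of $\tau$, and it only forwards messages.

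Like TAG, the protocol first builds trees and then pipelines over them. Call a graph $(\lambda,h)$-connected if every two nodes can exchange $\lambda$ units of flow along paths of at most $h$ edges. In such a graph we construct $\lambda$ shallow, nearly disjoint trees in $\tilde O(h)$ rounds (Theorem 1). On the other hand, the existence of any $\tau$-round protocol forces the graph to be $(k/(4\tau),2\tau)$-connected. These two facts give the main result.

The same trees give universally optimal aggregation of vectors (Theorem 5). Finally, we consider messages with different sets of sinks, and show that forwarding is within a factor $O(\log^2 n)$ of network coding (Theorem 6).

| Task | Graph | Rounds |
|---|---|---|
| Packing $\lambda$ trees | $(\lambda,h)$-connected | $O(h\log^4 n)$ |
| $k$-dissemination | $(\lambda,h)$-connected | $O(h\log^4 n+\frac{k}{\lambda}\log n)$ |
| $k$-dissemination | **any graph** | $O(\tau\log^4 n)$ |
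| Aggregation of $k$-vectors | any graph | $O(\tau\log^4 n)$ |
| Multiple multicast by forwarding (*) | any graph | $O(\tau\log^2 n)$ |

*Table 1: Our results. In each row, $\tau$ is the optimum for that task. (\*) This schedule is centralized. The other rows are deterministic distributed protocols.*

Our optimality is up to a polylogarithmic factor, not a constant. The results concern CONGEST, and we make no claim about the one-contact gossip model.

### 1.2 Related Work

Universal optimality was proposed by Garay, Kutten and Peleg [11]. Haeupler, Wajc and Zuzic [17] achieved it for minimum spanning tree and related problems when the topology is known.

For $k$-dissemination, Ghaffari [12] constructed a near-optimal tree packing in $\tilde O(k+D)$ rounds. This helps with later batches of messages, but the construction takes as long as sending the first batch over one tree. Chandra et al. [5] gave a randomized $\tilde O((n+k)/\kappa)$-round protocol for graphs of edge connectivity $\kappa$, which is near-optimal for $k=\Omega(n)$. Paramonov and Wattenhofer [20] gave a randomized protocol that is optimal up to the mixing time $t_{\rm mix}$ and logarithmic factors.

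The closest works are centralized. Chuzhoy, Parter and Tan [6] proved that tree packings with our depth and congestion exist when all pairs have $\lambda$ short edge-disjoint paths. Emdin, Guerraoui and Paramonov [10] recently characterized the optimal coded broadcast time by cuts in the time-expanded graph. They also gave a centralized forwarding schedule of length $O(\tau\log n)$, and left an $\tilde O(\tau)$-round CONGEST protocol open. We follow these two papers in repeatedly shrinking a set of terminals. Lemma 2 is a fractional form of a lemma of [6], and Lemma 1 is the standard cut bound [1, 10].

To shrink the set in a distributed way, we need short flows in time nearly *linear* in their length $h$. The algorithms of Haeupler, Hershkowitz and Saranurak [13] are more accurate than we need, but their time is a higher power of $h$. We use Nesterov's dual extrapolation [19] with a version of Sherman's regularizer [22], analyzed in the manner of Cohen, Sidford and Tian [8]. Our version needs no global normalization, so every iteration is local. Our rounding combines E. Cohen's bit-by-bit method [7] with the cutting of long trails used in degree splitting [18].

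Table 2 compares the bounds on the Cartesian product of an $m$-node path and three copies of $K_m$, with $n=m^4$ and $k=\sqrt n$. This graph is $(m/2,m+3)$-connected. Indeed, for each $a\in[m]$ one can set the first clique coordinate to $a$, correct the other three coordinates, and then correct the first. These $m$ routes use each edge at most twice.

| Protocol | General bound | On this instance |
|---|---|---|
| One tree, or [12] | $\tilde O(k+D)$ | $\tilde O(n^{1/2})$ |
| [5] | $\tilde O((n+k)/\kappa)$ | $\tilde O(n^{3/4})$ |
| [20] | $\tilde O(\tau\, t_{\rm mix})$ | $\tilde O(n)$ |
| TPS | $\tilde O(\tau)$ | $\tilde O(n^{1/4})$ |

*Table 2: Comparison with earlier distributed protocols.*

The advantage of coding in completion time is known to be polylogarithmic for multiple unicast [16] and $O(\log n)$ for broadcast [10]. Braverman and He [4] list multiple multicast as open. Our proof for that case uses, as [16] does, padded decompositions of a metric that combines edge weights and hop counts.

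Section 2 gives definitions. Section 3 constructs the trees, and Section 4 presents TPS and proves its optimality. Sections 5 and 6 treat aggregation and multiple multicast. Deferred proofs are in the appendix.

## 2 Preliminaries

The network is a connected undirected graph $G=(V,E)$ with $n\ge2$ nodes and diameter $D$. Parallel edges are allowed and model faster links. In each synchronous round, every edge carries one packet of $b\ge\log_2 n$ bits in each direction. Allowing silence or shorter packets would change the optimum by at most a factor of two.

Nodes have distinct $O(\log n)$-bit identifiers, and initially know only their own links and inputs. The number of edges, the number of messages and all integer parameters are at most polynomial in $n$. In $O(D)$ rounds the nodes can build a BFS tree and use it to compute sums and prefix sums [21].

**The task.** There are $k\ge1$ messages of $b$ bits each. Message $i$ starts at a source $s_i$ and must reach a set $U_i$ of sinks. This general task is *multiple multicast*. In *$k$-dissemination among $U$*, all sources lie in $U$ and $U_i=U$ for every $i$. Each node knows whether it is in $U$. The case $U=V$ is $k$-dissemination.

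**Definition 1 (Optimal time).** For an instance $(G,(s_i),(U_i))$, let $\tau$ be the least $T$ for which there is a $T$-round protocol with the following guarantee: for every content of the messages, with probability greater than $1/2$, all sinks output their messages correctly. The protocol may depend on the instance, use shared randomness, and send arbitrary functions of what the nodes know.

We ignore trivial instances with $\tau=0$.

A *flow* is a finite family of paths with nonnegative weights. Its *value* is the total weight. The *load* of an edge is the total weight of the paths that use it. The *length* of the flow is the sum, over its paths, of the weight times the number of edges.

**Definition 2 ($(\lambda,h)$-connectivity).** A set $U\subseteq V$ is $(\lambda,h)$-connected if every two distinct nodes of $U$ are joined by a flow of value $\lambda$, with all loads at most 1, whose paths have at most $h$ edges.

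Every set is $(1,D)$-connected. The next lemma, proved in the appendix, is all that we use about the optimal protocol.

**Lemma 1.** Let $I$ be a set of messages and $Z$ a set of nodes with $Z\cap U_i\neq\emptyset$ for all $i\in I$. Then there are paths $P_i$, $i\in I$, such that $P_i$ leads from $s_i$ to some node of $Z$ and has at most $\tau$ edges, and every edge lies on at most $2\tau$ of them.

## 3 Packing Shallow Trees

This section shows that short connectivity can be turned into trees in time nearly linear in the path length.

**Theorem 1.** There is a deterministic algorithm that, given $U$ and integers $\lambda\ge1$ and $h\ge D$, runs for $O(h\log^4 n)$ rounds and either reports failure to all nodes or constructs $\lambda$ numbered trees such that:

- each tree contains $U$ and has depth $O(h\log n)$ from a common root;
- each edge belongs to $O(\log n)$ trees.

It does not fail if $U$ is $(\lambda,h)$-connected.

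The algorithm maintains a set $X$ of active nodes, initially $U$. The proof has four steps:

- Show that all active nodes can simultaneously send $\lambda$ units of short flow to other active nodes.
- Split $X$ into senders and receivers so that a constant fraction of this flow goes from senders to receivers.
- Compute a comparable integral flow, and deactivate every sender that obtains $\lambda$ walks.
- Repeat until one node is left, and put the $j$-th walk of every node into tree $j$.

It does not matter which receiver a walk reaches, because every receiver will itself join all $\lambda$ trees. The third step is therefore a single-commodity problem. The following theorem solves it.

**Theorem 2.** Let $A,Z\subseteq V$ be disjoint, and let $\sigma,H,K$ be positive integers with $K=O(1)$. Call a flow from $A$ to $Z$ *admissible* if its paths have at most $H$ edges, its loads are at most $K$, and at most $\sigma$ weight starts at each node. There is a deterministic algorithm with two stages.

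(a) After $O(H\log^2 n+D)$ rounds, all nodes know a number $\nu$. If an admissible flow of value $F\ge1$ exists, then $\nu\ge F/4$.

(b) After $O(H\log^2 n\log^* n)$ further rounds, the nodes have constructed at least $\nu$ walks from $A$ to $Z$. Each has at most $4H$ edges, at most $\sigma$ start at any node, and together they use each edge at most $2K$ times. Every node knows the walks that start at it and can forward along those that visit it.

Stage (a) solves a game between arc flows and node potentials. Its error after $N$ local iterations is $O(HF\log n/N)$, which is proportional to $F$ however large the graph is. Stage (b) rounds the flow one bit at a time. The full proof is in the appendix, as is the proof of the next lemma.

**Lemma 2.** Let $X$ be $(\lambda,h)$-connected, with $|X|\ge2$. There is a flow in which every $v\in X$ sends weight $\lambda$ to $X\setminus\{v\}$, all loads are at most 2, and the length is at most $2h\lambda|X|$.

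*Proof of Theorem 1.* Encode the identifiers by a fixed binary code of length $O(\log n)$ and relative distance at least $1/4$, such as the greedy Gilbert–Varshamov code. For each coordinate and each bit, take the set of nodes whose codeword has that bit in that coordinate. This gives sets $S_1,\dots,S_q$ with $q=O(\log n)$. For every ordered pair $u\neq v$, at least $q/8$ of the sets contain $u$ but not $v$.

Start with $X=U$. While $|X|\ge2$, perform the following phase.

1. For each $j\le q$, run stage (a) of Theorem 2 with
$$A=X\cap S_j,\quad Z=X\setminus S_j,\quad \sigma=128\lambda,\quad K=256,\quad H=4h.$$
2. If every run returns $\nu<2\lambda|X|$, report failure. Otherwise run stage (b) for the first $j$ with $\nu\ge2\lambda|X|$.
3. Every node at which at least $\lambda$ walks start keeps exactly $\lambda$ of them, numbers them $0,\dots,\lambda-1$, and leaves $X$. The other walks are discarded.

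*No failure.* Suppose that $U$, and hence $X$, is $(\lambda,h)$-connected. In the flow of Lemma 2, the paths with at most $4h$ edges have total weight at least $\lambda|X|/2$, by Markov's inequality. Averaging over $j$ gives a set $S_j$ such that these paths carry weight at least $\lambda|X|/16$ from $X\cap S_j$ to $X\setminus S_j$. Multiplying their weights by 128 gives an admissible flow of value at least $8\lambda|X|$. The corresponding run returns $\nu\ge2\lambda|X|$.

*Progress.* Consider any phase that does not fail. It produces at least $2\lambda|X|$ walks. Nodes with fewer than $\lambda$ walks account for at most $\lambda|X|$ of them, and no node has more than $128\lambda$. So at least $|X|/128$ nodes leave $X$. Their walks end in $Z$, and all nodes of $Z$ remain active. After $O(\log n)$ phases exactly one node remains, and we take it as the root.

*The trees.* Each node sends the numbers of its walks along them. Let $G_i$ be the union of the walks numbered $i$. In $G_i$, every non-root node of $U$ is within $16h$ edges of a node that stayed active longer. Hence $G_i$ is connected, contains $U$, and has radius $O(h\log n)$ around the root. An edge is used at most 512 times per phase, so it belongs to $O(\log n)$ of the graphs $G_i$. We run BFS from the root in all of them at once, spending $O(\log n)$ rounds per step. This yields the trees in $O(h\log^2 n)$ rounds.

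*Time.* Since $D\le h$, a phase takes $q\cdot O(h\log^2 n)+O(h\log^2 n\log^* n)=O(h\log^3 n)$ rounds. The total is $O(h\log^4 n)$. ∎

## 4 TPS: $k$-dissemination with Tree Packings

The protocol tries longer paths and fewer trees until the packing succeeds.

> **Protocol TPS**
>
> *Initialization.* Build a BFS tree. Compute $n$, $k$, $|E|$, the largest identifier, and a number $\hat D\in[D,2D]$. Number the messages consecutively.
>
> *Phase 1.* For $h=\hat D,2\hat D,4\hat D,\dots$, run the algorithm of Theorem 1 with $\lambda=\lceil k/(h\log^3 n)\rceil$. Stop at the first success.
>
> *Phase 2.* Assign message $i$ to tree $i\bmod\lambda$. In every tree, pipeline the assigned messages up to the root and then down to all nodes.

**Theorem 3.** For all $\lambda^*>0$ and $h^*$ such that $U$ is $(\lambda^*,h^*)$-connected, TPS completes $k$-dissemination among $U$ in
$$O\Big((h^*+D)\log^4 n+\frac{k}{\lambda^*}\log n\Big)\text{ rounds.}$$

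*Proof.* Let $h_0=\max\{\hat D,\ h^*,\ 2k/(\lambda^*\log^3 n)\}$. If $h\ge h_0$, then $\lambda\le\lceil\lambda^*/2\rceil$, so either $\lambda=1$ or $\lambda\le\lambda^*$. In both cases $U$ is $(\lambda,h)$-connected. Phase 1 therefore stops with $h\le2h_0$. It also stops no later than when $\lambda=1$, so $h$ stays polynomial in $n$. The costs of the attempts form a geometric series with sum $O(h\log^4 n)$.

Pipelining $p$ messages up and down a tree of depth $d$ takes $O(p+d)$ steps [21]. In Phase 2 we have $p\le\lceil k/\lambda\rceil=O(h\log^3 n)$ and $d=O(h\log n)$. One step of all trees together takes $O(\log n)$ rounds. So Phase 2 also takes $O(h\log^4 n)$ rounds. Substituting $h\le2h_0$ gives the bound. ∎

### 4.1 Optimality on Every Graph

We can now prove the main result.

**Theorem 4.** On every graph and for every placement of the messages, TPS completes $k$-dissemination in $O(\tau\log^4 n)$ rounds. For $k$-dissemination among an arbitrary set $U$, it takes $O((\tau+D)\log^4 n)$ rounds.

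*Proof.* Let $u,v\in U$ be distinct. Apply Lemma 1 to all $k$ messages, once with $Z=\{u\}$ and once with $Z=\{v\}$. Joining the two paths of each message at its source gives $k$ walks from $u$ to $v$. Each has at most $2\tau$ edges, and together they use every edge at most $4\tau$ times. Shorten them to paths and give each weight $1/(4\tau)$. This shows that $U$ is $(k/(4\tau),2\tau)$-connected.

Theorem 3 now gives $O((\tau+D)\log^4 n)$ rounds. When $U=V$, the same walks show that $D\le2\tau$. ∎

In particular, TPS matches every randomized or coded protocol on every graph class, up to a factor $O(\log^4 n)$. For example, it attains the bounds of [5] and [20] deterministically, up to polylogarithmic factors.

## 5 Optimal Aggregation Using TPS

Let $\oplus$ be an associative and commutative operation on $b$-bit words with an identity element, such as maximum or addition modulo $2^b$. In *vector aggregation*, also called all-reduce, every node holds $k$ words and must learn the coordinatewise aggregate of all $n$ vectors. Let $\tau_\oplus$ be the optimal time for this task on $G$, over protocols as in Definition 1.

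**Theorem 5.** Vector aggregation can be solved deterministically in $O(\tau_\oplus\log^4 n)$ rounds on every graph, without knowledge of the topology.

*Proof.* Run Phase 1 of TPS with $U=V$. Aggregate coordinate $i$ up tree $i\bmod\lambda$ and send the result down, pipelining the coordinates within each tree. This has the same time bound as Phase 2.

If one node holds an arbitrary vector and all other nodes hold identity elements, then aggregation solves $k$-dissemination from that node. The optimum $\tau$ of that instance is therefore at most $\tau_\oplus$, and the proof of Theorem 4 gives the bound. ∎

## 6 Messages with Different Sets of Sinks

Lemma 1 also limits what coding can achieve when the sets $U_i$ are arbitrary.

**Theorem 6.** Every multiple multicast instance has a schedule of $O(\tau\log^2 n)$ rounds in which nodes only store, copy and forward messages.

We use two published results.

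- *Padded decompositions* [3]. There is $\beta=\Theta(1/\log n)$, with $\beta\le1$, such that every $n$-point metric has a random partition into clusters of diameter at most 1 in which each point is padded with probability at least $1/2$. A point is *padded* if its cluster contains all points within distance $\beta$ of it.
- *Multicast scheduling* [14]. Suppose each message is given a tree of depth at most $d$ rooted at its source, and each edge lies in at most $C$ trees. Then all messages can be forwarded along their trees in $O(C+d+\log^2 n)$ rounds. Parallel edges are handled by subdividing them.

*Proof.* Fix edge weights $w_e\ge0$ with $\sum_e w_e=1$. We will find, for each $i$, a tree of depth $O(\tau\log^2 n)$ that is rooted at $s_i$ and contains $U_i$, so that the weights of all $k$ trees sum to $O(\tau\log^2 n)$.

This suffices. By the minimax theorem, there is then a distribution on such systems of trees under which every edge lies in $O(\tau\log^2 n)$ trees in expectation. Sample the $k$ trees independently from their marginals. By the Chernoff bound and a union bound, with positive probability every edge lies in $O(\tau\log^2 n)$ sampled trees. Multicast scheduling then gives the theorem.

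*Constructing the trees.* Let $H=\lceil2\tau/\beta\rceil$. Let $r_j=2^j/(kn)$ for $j=0,\dots,J$, where $J=O(\log n)$ is the least index with $r_J\ge2$. Let $d_j$ be the shortest-path metric with edge lengths $w_e/r_j+1/H$.

Put $Y_i^{-1}=U_i\cup\{s_i\}$. Let $Y_i^j$ be a maximal subset of $Y_i^{j-1}$ that contains $s_i$ and has all pairwise $d_j$-distances greater than 1. By Lemma 1, every node of $U_i$ is within $\tau$ edges of $s_i$. Its $d_J$-distance from $s_i$ is thus at most $1/2+\tau/H\le1$, and so $Y_i^J=\{s_i\}$.

Join each node of $Y_i^{j-1}\setminus Y_i^j$ to $Y_i^j$ by a path of $d_j$-length at most 1. Such a path has at most $H$ edges and weight at most $r_j$. For each $i$, take a BFS tree from $s_i$ in the union of these paths. Its depth is at most $(J+1)H=O(\tau\log^2 n)$. Writing $m_j=\sum_i(|Y_i^j|-1)$, the total weight of the trees is at most
$$\sum_{j=0}^{J}r_jm_{j-1}\le1+2\sum_{j=0}^{J-1}r_jm_j.$$
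It remains to show that $r_jm_j\le16\tau/\beta$ for every $j\ge0$.

*Bounding one scale.* There are $m_j$ pairs $(i,u)$ with $u\in Y_i^j\setminus\{s_i\}$. Choose a partition for $d_j$ in which $u$ is padded for at least half of them. For a cluster $C$, let $I_C$ and $Z_C$ be the messages and the nodes of the padded pairs with $u\in C$.

Since $C$ has diameter at most 1, it contains at most one node of each $Y_i^j$. Hence $\sum_C|I_C|\ge m_j/2$, and $s_i\notin C$ for every $i\in I_C$.

Apply Lemma 1 to $I_C$ and $Z_C$. Each resulting path starts outside $C$ and ends at a padded node of $C$. Consider its suffix from its last node outside $C$. This suffix has $d_j$-length greater than $\beta$, and all its edges have an end in $C$. The terms $1/H$ contribute at most $\tau/H\le\beta/2$ to that length, so its weight is at least $r_j\beta/2$. Therefore
$$|I_C|\,\frac{r_j\beta}{2}\le2\tau\sum_{e:\ e\cap C\neq\emptyset}w_e.$$
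Each edge meets at most two clusters. Summing over $C$ gives $m_jr_j\beta/4\le4\tau$, as required. ∎

## Appendix

### Table of notations

| Symbol | Meaning |
|---|---|
| $n,\ D,\ b$ | Number of nodes, diameter, packet size |
| $k,\ s_i,\ U_i$ | Number of messages, source and sinks of message $i$ |
| $\tau$ | Optimal time of the instance |
| $\lambda,\ h$ | Flow value and path length in Definition 2 |
| $A,\ Z$ | Senders and receivers in Theorem 2 |
| $\sigma,\ K,\ H$ | Supply, edge capacity and path length in Theorem 2 |

### Proof of Lemma 1

Form a directed network with nodes $(v,t)$ for $v\in V$ and $0\le t\le\tau$, a super-source and a super-sink. For $0\le t<\tau$, add:

- an arc $(v,t)\to(v,t+1)$ of infinite capacity for each node $v$;
- unit *transmission arcs* $(u,t)\to(v,t+1)$ and $(v,t)\to(u,t+1)$ for each edge $uv$.

Also add a unit arc from the super-source to $(s_i,0)$ for each $i\in I$, and an infinite arc from $(z,\tau)$ to the super-sink for each $z\in Z$.

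Consider a finite cut with source side $S$. Let $I'=\{i\in I:(s_i,0)\in S\}$, and let $c$ be the number of transmission arcs leaving $S$. The cut has capacity $|I|-|I'|+c$.

Run the optimal protocol on independent uniform messages. Fix its random bits and all messages outside $I'$. We claim that for every $(v,t)\notin S$, the state of $v$ after round $t$ is determined by the $c$ packets that cross the cut. For $t=0$ this holds because $v$ has no message of $I'$. If $(v,t+1)\notin S$, then $(v,t)\notin S$, since the cut is finite. Each packet that $v$ receives in round $t+1$ either crosses the cut or comes from a state that is already determined. The claim follows by induction.

The joint output of $Z$ thus takes at most $2^{bc}$ values. On success it determines all messages of $I'$, so the success probability is at most $2^{b(c-|I'|)}$. Since it exceeds $1/2$, we get $c\ge|I'|$.

Every cut therefore has capacity at least $|I|$, and there is an integral flow of value $|I|$. Decompose it into paths, project them to $G$, and erase loops. Each path has at most $\tau$ edges, and each edge of $G$ has only $2\tau$ transmission arcs. ∎

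### Proof of Lemma 2

Consider all flows in which each $v\in X$ sends weight $\lambda$ to $X\setminus\{v\}$. Their vectors of loads and length form a polytope. Suppose that no point of it satisfies the stated bounds. By separation, there are $w_e\ge0$ and $\mu\ge0$ such that the shortest-path distance $d$ for the edge lengths $\ell_e=w_e+\mu$ satisfies
$$\lambda\sum_{v\in X}d(v,X\setminus\{v\})>2\sum_e w_e+2\mu h\lambda|X|.\tag{1}$$

Let $r_v=d(v,X\setminus\{v\})/2$ and $f_v(u)=\min\{r_v,d(v,u)\}$. For distinct $v,v'\in X$ we have $r_v+r_{v'}\le d(v,v')$, so the open balls of radii $r_v$ are disjoint. For every edge $e=uu'$,
$$\sum_{v\in X}|f_v(u)-f_v(u')|\le\ell_e.$$
Indeed, only balls containing $u$ or $u'$ contribute. If there is one such ball, use the fact that $f_v$ is 1-Lipschitz. If $u$ and $u'$ lie in different balls, centered at $v$ and $v'$, the sum is $r_v-d(v,u)+r_{v'}-d(v',u')\le\ell_e$.

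We can therefore write $|f_v(u)-f_v(u')|=\theta_{v,e}\ell_e$ with $\theta_{v,e}\ge0$ and $\sum_v\theta_{v,e}\le1$. Along a path $P$ from $v$ to another node of $X$, the function $f_v$ goes from $0$ to $r_v$. Hence
$$r_v\le\sum_{e\in P}\theta_{v,e}w_e+\mu|P|.$$
Summing over the weighted paths of a flow from Definition 2 gives $\lambda r_v\le\sum_e\theta_{v,e}w_e+\mu h\lambda$. Summing over $v\in X$ contradicts (1). ∎

### Proof of Theorem 2

Let $V'=V\setminus Z$. Replace each edge by two opposite *edge arcs* of capacity $K$, and delete the arcs whose tail is in $Z$. Give each $v\in A$ an incoming *supply arc* of capacity $\sigma$, which has no tail. Let $m$ be the number of arcs and $u_a$ the capacity of arc $a$.

A vector $x$ on the arcs is *feasible* if $0\le x\le u$. We do not require flow conservation. For $v\in V'$, let $(Mx)_v$ be the inflow minus the outflow at $v$. Let $\mathrm{in}(x)$ be the sum of $x$ over supply arcs, and $\mathrm{len}(x)$ its sum over edge arcs. For a price $\mu>0$, define
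$$\mathrm{val}_\mu(x)=\mathrm{in}(x)-\mu\,\mathrm{len}(x)-\sum_{v\in V'}\max\{0,(Mx)_v\}.$$

We use two lemmas, proved below.

**Lemma 3.** In $O(H\log^2 n)$ rounds the nodes can compute a feasible $x$ whose entries are multiples of $2^{-J}$, for some $J=O(\log n)$, such that $\mathrm{val}_{1/(2H)}(x)\ge F/4$ whenever an admissible flow of value $F\ge1$ exists.

**Lemma 4.** Given such an $x$, in $O(H\log^2 n\log^* n)$ rounds the nodes can compute a feasible integral $x'$ with $\mathrm{val}_{1/(4H)}(x')\ge\mathrm{val}_{1/(2H)}(x)$.

For stage (a), apply Lemma 3 and compute $\nu=\mathrm{val}_{1/(2H)}(x)$ on a BFS tree.

For stage (b), apply Lemma 4 and view each arc $a$ as $x'_a$ unit copies. Each $v\in V'$ matches as many of its incoming copies as possible to distinct outgoing copies. Following the matchings from the supply copies gives $\mathrm{in}(x')$ walks that share no copy. Each ends in $Z$ or at an unmatched incoming copy.

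There are $\sum_v\max\{0,(Mx')_v\}$ unmatched incoming copies. At most $\mathrm{len}(x')/(4H)$ walks have more than $4H$ edges. So at least $\mathrm{val}_{1/(4H)}(x')\ge\nu$ walks reach $Z$ within $4H$ edges. Feasibility gives the bounds $\sigma$ and $2K$. The senders identify these walks in $O(KH)$ rounds by sending probes for $4H$ steps and receiving acknowledgments. ∎

### Proof of Lemma 3

**The game.** Let $c_a=1$ on supply arcs and $c_a=-1/(2H)$ on edge arcs. Let $\Omega$ be the set of pairs $z=(x,y)$ with $x$ feasible and $y\in[0,1]^{V'}$. Put
$$L(x,y)=\langle c,x\rangle-\langle y,Mx\rangle,\qquad g(x,y)=(M^{\top}y-c,\ -Mx).$$
Then $\mathrm{val}_{1/(2H)}(x)=\min_yL(x,y)$. For $z=(x,y)$ and $z^*=(x^*,y^*)$, expanding gives
$$\langle g(z),z-z^*\rangle=L(x^*,y)-L(x,y^*).\tag{2}$$

An *incidence* is a pair $(a,v)$ in which $v\in V'$ is an end of arc $a$. Each arc has $n_a\in\{1,2\}$ incidences. Define the nonnegative regularizer
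$$\Psi(x,y)=\sum_{(a,v)}\psi(x_a,y_v),\qquad\psi(x,y)=xy^2+12\big(x\ln(mx)-x+1/m\big).$$
Its Bregman divergence is $B(z,z')=\Psi(z')-\Psi(z)-\langle\nabla\Psi(z),z'-z\rangle$.

**Claim 1.** For $z,w,z^+\in\Omega$ with positive arc coordinates,
$$|\langle g(w)-g(z),z^+-w\rangle|\le5\big(B(z,w)+B(w,z^+)\big).$$

*Proof.* First consider two scalar pairs $(x,y)$ and $(x',y')$. Let $\Delta=y'-y$ and $p=|\sqrt{x'}-\sqrt x|$. The divergence of $\psi$ is
$$B_\psi=x'\Delta^2+2y\Delta(x'-x)+12\big(x'\ln(x'/x)-x'+x\big).$$
The last bracket is at least $p^2$, because $\ln(x'/x)\ge2(1-\sqrt{x/x'})$. Also,
$$|x'-x|\le2p\sqrt{\min\{x,x'\}}+p^2.\tag{3}$$
Since $|y|,|\Delta|\le1$, the middle term of $B_\psi$ has absolute value at most
$$4p\sqrt{x'}\,|\Delta|+2p^2\le x'\Delta^2/2+10p^2.$$
Thus $B_\psi\ge x'\Delta^2/2+2p^2$. Using $x\le2x'+2p^2$, we obtain
$$2p^2\le B_\psi,\qquad\max\{x,x'\}\,\Delta^2\le4B_\psi.\tag{4}$$

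Now fix an incidence. Write $(x^0,y^0)$, $(x^1,y^1)$, $(x^2,y^2)$ for its coordinates in $z,w,z^+$. Let $p_i,\Delta_i,B_i$ be the quantities above for the move from pair $i-1$ to pair $i$. The incidence contributes
$$\pm\big[\Delta_1(x^2-x^1)-(x^1-x^0)\Delta_2\big]$$
to the inner product. By (3) and (4),
$$|\Delta_1|\,|x^2-x^1|\le2p_2\sqrt{x^1}\,|\Delta_1|+p_2^2\le x^1\Delta_1^2+2p_2^2\le4B_1+B_2.$$
In the same way, $|\Delta_2|\,|x^1-x^0|\le4B_2+B_1$. Summing over the incidences proves the claim. ∎

**Local minimization.** For a vector $\xi$ indexed by the arcs and by $V'$, let
$$\Phi(\xi)=\min_{z\in\Omega}\{\langle\xi,z\rangle+\Psi(z)\},$$
and let $\Pi(\xi)=(x,y)$ be a minimizer. Minimizing in each coordinate separately shows that
$$x_a=\min\Big\{u_a,\ \frac1m\exp\Big(-\frac{\xi_a+\sum_{v\in a\cap V'}y_v^2}{12n_a}\Big)\Big\},\qquad
y_v=\min\Big\{1,\ \frac{\max\{0,-\xi_v\}}{2\sum_{a\ni v}x_a}\Big\}.\tag{5}$$
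In particular $x>0$. First-order optimality gives, for all $z'\in\Omega$,
$$\langle\xi,z'\rangle+\Psi(z')\ge\Phi(\xi)+B(\Pi(\xi),z').\tag{6}$$

View (5) as a map from $y$ to $x$ and then to a new $y$. If $y$ changes by at most $\zeta$ in each coordinate, each $\ln x_a$ changes by at most $\zeta/6$, and so does each $\ln\sum_{a\ni v}x_a$. For $\alpha\ge0$, the function $t\mapsto\min\{1,\alpha e^{-t}\}$ is 1-Lipschitz. So the new $y$ changes by at most $\zeta/6$. The map is a contraction, and the $y$-part of $\Pi(\xi)$ is its unique fixed point.

Store $\xi_v$ at $v$ and $\xi_a$ at the ends of $a$. To apply the map once, each node only sends $y_v$ to its neighbors. Call an error *negligible* if it can be made smaller than any prescribed inverse polynomial in $n$ by increasing constants. After $O(\log n)$ applications, with $y$ rounded to $O(\log n)$ bits each time, the error in $y$ is negligible. Since $x_a\le u_a$, the errors in $x$ and $g(x,y)$ are negligible too. Thus the nodes compute $\Pi(\xi)$ and $g(\Pi(\xi))$ with negligible error in $O(\log n)$ rounds. The two ends of an arc use the same rounded data and obtain the same values.

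**The iteration.** Set $\xi_0=0$. For $t=0,\dots,N-1$, let
$$z_t=\Pi(\xi_t),\qquad w_t=\Pi(\xi_t+g'_t/5),\qquad\xi_{t+1}=\xi_t+g_t/5,$$
and let $z_N=\Pi(\xi_N)$. Here $z_t$ and $w_t$ are exact minimizers, while $g'_t$ and $g_t$ are the computed approximations of $g(z_t)$ and $g(w_t)$. Applying (6) twice,
$$\begin{aligned}
\Phi(\xi_{t+1})&=\langle\xi_t+g'_t/5,z_{t+1}\rangle+\Psi(z_{t+1})+\tfrac15\langle g_t-g'_t,z_{t+1}\rangle\\
&\ge\langle\xi_t+g'_t/5,w_t\rangle+\Psi(w_t)+B(w_t,z_{t+1})+\tfrac15\langle g_t-g'_t,z_{t+1}\rangle\\
&\ge\Phi(\xi_t)+\tfrac15\langle g_t,w_t\rangle+\Big[B(z_t,w_t)+B(w_t,z_{t+1})+\tfrac15\langle g_t-g'_t,z_{t+1}-w_t\rangle\Big].
\end{aligned}$$
The points of $\Omega$ have polynomially bounded $\ell_1$-norm. So, by Claim 1, the bracket is nonnegative up to a negligible error.

Sum over $t$, and use $\Phi(0)\ge0$ and $\Phi(\xi_N)\le\langle\xi_N,z^*\rangle+\Psi(z^*)$. For every $z^*\in\Omega$ this gives
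$$\frac1N\sum_{t<N}\langle g(w_t),w_t-z^*\rangle\le\frac{5\Psi(z^*)}{N}+\frac1{16},\tag{7}$$
where the last term absorbs the negligible errors.

**The guarantee.** Take an admissible flow of value $F\ge1$, stop each path at its first node in $Z$, and let $x^*$ be the resulting arc vector. It is feasible, $Mx^*=0$, and $\|x^*\|_1\le(H+1)F$. Hence $L(x^*,y)\ge F/2$ for all $y$. Since $\ln(mu_a)=O(\log n)$, we also have $\Psi(x^*,y^*)=O(HF\log n)$ for all $y^*$.

Choose $N=\Theta(H\log n)$ large enough that $5\Psi(x^*,y^*)/N\le F/8$. This choice does not depend on $F$. Let $\bar x$ be the average of the arc parts of the $w_t$. By (2), (7) and the linearity of $L$ in $x$,
$$\mathrm{val}_{1/(2H)}(\bar x)=\min_{y^*}L(\bar x,y^*)\ge\frac F2-\frac F8-\frac1{16}.$$

The nodes hold a feasible approximation of $\bar x$ with negligible error, and they round it down to multiples of $2^{-J}$. The function $\mathrm{val}_{1/(2H)}$ is 3-Lipschitz in each coordinate. For a suitable $J=O(\log n)$, these two steps lose at most $1/16$. The final value is at least $3F/8-1/8\ge F/4$. The $N$ iterations take $O(H\log^2 n)$ rounds. ∎

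### Proof of Lemma 4

Let $\ell$ be the least power of two with $\ell\ge8HJ$. We describe a step that takes a feasible $x$ with entries in $\delta\mathbb Z$, where $\delta\le1/2$ is a power of two, and a price $\mu$. It returns a feasible $x'$ with entries in $2\delta\mathbb Z$ such that
$$\mathrm{val}_\mu(x')\ge\mathrm{val}_{\mu+2/\ell}(x).\tag{8}$$
Apply it $J$ times, with price $1/(2H)-2j/\ell$ in the $j$-th step. The result is integral and the last price is at least $1/(4H)$. Since $\mathrm{val}_\mu$ is nonincreasing in $\mu$, this gives the required inequality.

**Trails.** Call an arc *odd* if $x_a/\delta$ is odd. Each $v\in V'$ pairs up its incident odd arcs, ignoring directions. One arc is left unpaired exactly when $(Mx)_v/\delta$ is odd. Nodes of $Z$ pair nothing. The pairings partition the odd arcs into open and closed trails. Each edge carries at most two arcs, so all trails can communicate in parallel with constant slowdown.

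We cut the trails into pieces of $O(\ell)$ arcs, so that in every trail with more than one piece, each piece has at least $\ell$ edge arcs. To do so, start with single edge arcs, attaching each supply arc to its neighbor on the trail if it has one.

Suppose that the pieces of a trail have lengths in $[t,2t)$ and there are at least two of them. Compute a maximal matching of consecutive pieces, which takes $O(t\log^* n)$ rounds [9, 21]. Merge the matched pairs, attach each unmatched piece to an adjacent pair, and halve any resulting piece of length at least $4t$. The lengths are now in $[2t,4t)$. Repeating for $t=1,2,\dots,\ell/2$ takes $O(\ell\log^* n)$ rounds.

Let $\gamma_v$ be the number of pairs at $v$ whose two arcs lie in different pieces. Every odd arc carries at least $\delta$, so
$$\sum_v\gamma_v\le\frac{\mathrm{len}(x)}{\delta\ell}.\tag{9}$$

**Pushing.** Let $\theta_v=1$ if $(Mx)_v>0$, and $\theta_v=0$ otherwise. The linear function
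$$\Lambda(\tilde x)=\mathrm{in}(\tilde x)-\mu\,\mathrm{len}(\tilde x)-\sum_{v\in V'}\theta_v(M\tilde x)_v$$
satisfies $\Lambda(x)=\mathrm{val}_\mu(x)$.

To *push* along a piece in one of its two directions, add $\delta$ to the arcs traversed forward and subtract $\delta$ from those traversed backward. The two directions change $\Lambda$ by opposite amounts. In $O(\ell)$ rounds, each piece finds a direction that does not decrease $\Lambda$ and pushes along it. Let $x'$ be the result. Then $\Lambda(x')\ge\Lambda(x)$, and all entries of $x'$ lie in $2\delta\mathbb Z$. The capacities are integers, so every odd arc had $\delta\le x_a\le u_a-\delta$. Hence $x'$ is feasible.

Consider the change in $(Mx)_v$. A pair of arcs within one piece contributes zero. A pair split between pieces contributes at most $2\delta$ in absolute value. An unpaired arc contributes $\pm\delta$, but in that case $|(Mx)_v|\ge\delta$. Therefore $(Mx')_v\ge-2\delta\gamma_v$ if $\theta_v=1$, and $(Mx')_v\le2\delta\gamma_v$ if $\theta_v=0$. In both cases,
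$$\max\{0,(Mx')_v\}\le\theta_v(Mx')_v+2\delta\gamma_v.$$
Together with (9), this gives
$$\mathrm{val}_\mu(x')\ge\Lambda(x')-2\delta\sum_v\gamma_v\ge\mathrm{val}_\mu(x)-\frac{2\,\mathrm{len}(x)}{\ell},$$
which is (8). The $J$ steps take $O(J\ell\log^* n)=O(H\log^2 n\log^* n)$ rounds. ∎
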